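\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,hyperref}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\M}{\mathbb{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ol}{\overline}
\newcommand{\ve}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title{Surfaces on which most eigenfunctions have maximal $L^p$ norm growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J50, 35P20; Secondary 53D25, 37J35, 81Q20}
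\keywords{Eigenfunction estimates, maximal $L^p$ norm growth, closed geodesics, invariant tori, quasimodes}

\begin{document}
\begin{abstract}
We show that for every $\ve>0$, every closed surface carries a smooth metric such that, in every orthonormal basis of Laplacian eigenfunctions, a subsequence of lower density at least $1-\ve$ has the maximal $L^p$ norm growth for all $6\le p\le\infty$. The closed geodesics of this metric have measure zero. So the theorem of Sogge and Zelditch, that typical eigenfunctions on such a surface do not have maximal growth for $2<p<6$, fails for every $p\ge6$. In particular, maximal growth of typical eigenfunctions, known on the round sphere for specially chosen bases, puts no restriction on the topology of a surface and does not require a positive measure of closed geodesics. The proof constructs a geodesic flow for which most of the phase space is foliated by invariant tori, each containing a pencil of geodesics through one point.
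\end{abstract}

\maketitle

\section{Introduction}
Let $(\M,g)$ be a closed connected Riemannian surface with non-negative Laplacian $\Delta$. If $\Delta u=\lambda^2u$ and $\lambda\ge1$, then the estimates of H\"ormander \cite{Ho} and Sogge \cite{So} give
\begin{equation}\label{eq:Sogge}
\|u\|_{L^p(\M)}\le C\lambda^{\sigma(p)}\|u\|_{L^2(\M)},\qquad
\sigma(p)=\begin{cases}
\frac14-\frac1{2p}, & \text{if }2<p\le6,\\
\frac12-\frac2p, & \text{if }6\le p\le\infty.
\end{cases}
\end{equation}
On the round sphere $\Sb^2$, this growth is attained by Gaussian beams for $p\le6$ and by zonal harmonics for $p\ge6$. These are rare members of the standard basis, and Sogge--Zelditch \cite{SZ2} asked whether a positive density of the elements of an eigenbasis can attain it. Bourgain and Han showed that this happens on $\Sb^2$ for $2<p\le6$; see \cite{Ha1}. Recently, Han \cite{Ha2} constructed, on every sphere and for every $p>2$, a whole orthonormal basis of spherical harmonics with maximal $L^p$ norm growth.

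These constructions use the very large multiplicities of the spherical spectrum, which go together with the periodicity of the geodesic flow. They also depend on the choice of the basis: a random basis of spherical harmonics has only logarithmic growth \cite{V}. For the low exponents, periodicity cannot be avoided. We say that the closed geodesics have measure zero if the periodic points of the geodesic flow form a null set in the unit cosphere bundle $S^*\M$. The following was proved in \cite{SZ2}.

\begin{thm}[Sogge--Zelditch]\label{thm:SZ}
Suppose that the closed geodesics of the surface $(\M,g)$ have measure zero. Then every orthonormal eigenfunction basis has a subsequence of density one along which
\[\|u_j\|_{L^p(\M)}=o\big(\lambda_j^{\sigma(p)}\big)\quad\text{for all }2<p<6.\]
\end{thm}

Han \cite{Ha1} asked what a positive density of eigenfunctions with maximal $L^p$ norm growth, for some $p>2$, implies about the geodesic flow. For $p<6$, Theorem \ref{thm:SZ} shows that it implies a positive measure of closed geodesics. One might expect at least as much rigidity for $p\ge6$. Indeed, by the local Weyl law, only $O(\lambda)$ of the roughly $\lambda^2$ eigenfunctions with frequency near $\lambda$ can have size $\lambda^{1/2}$ at any given point. In this paper, we show that there is no such rigidity.

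\begin{thm}\label{thm:main}
Let $\M$ be any closed connected surface, and let $0<\ve<1$. There are a smooth metric $g$ on $\M$ and a constant $c>0$ with the following properties.
\begin{enumerate}[\rm(i)]
\item The closed geodesics of $(\M,g)$ have measure zero.
\item Let $\{u_j\}$ be any orthonormal basis of $L^2(\M)$ with $\Delta u_j=\lambda_j^2u_j$ and $\lambda_1\le\lambda_2\le\cdots$. Then there is a set $\mathcal J\subset\N$ such that
\[\liminf_{n\to\infty}\frac{\#\{j\in\mathcal J:j\le n\}}{n}\ge1-\ve\]
and
\[\|u_j\|_{L^p(\M)}\ge c\lambda_j^{\frac12-\frac2p}\quad\text{for all }j\in\mathcal J\text{ and }6\le p\le\infty.\]
\end{enumerate}
\end{thm}

The theorem concerns exact eigenfunctions, and no choice of basis is involved. By Theorem \ref{thm:SZ}, its range of $p$ cannot be enlarged. So $p=6$ is the exact threshold at which a positive density of maximal eigenfunctions stops forcing a positive measure of closed geodesics. Also, ``smooth'' cannot be replaced by ``real analytic'': by \cite{SZ1}, an analytic surface with even one sequence of eigenfunctions of maximal $L^\infty$ norm growth is a sphere or a projective plane.

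Our construction is two-dimensional, and the constant $c$ degenerates as $\ve\to0$. We leave the following problem open.
\begin{prob}
Determine whether the analogue of Theorem \ref{thm:main} holds in dimensions $n\ge3$ for $p\ge\frac{2(n+1)}{n-1}$, and whether it can hold on some surface with $\ve=0$.
\end{prob}

\subsection{Outline of the proof}
A quasimode associated with an invariant torus in $S^*\M$ has size $\lambda^{1/2}$ at a point $x$ if the torus contains an arc of the fiber $S_x^*\M$, that is, a pencil of geodesics through $x$. On a surface of revolution, the torus of meridians is the standard example. We need tori of this kind to fill almost all of the phase space, with a focal point that moves from one torus to the next.

Take a Poincar\'e section over a curve in $\M$, with position coordinate $y$ and momentum coordinate $\eta$. Pencils are then the vertical segments $y=\text{const}$. So we want a return map that preserves a family of nested rectangles with rounded corners and rotates them at varying speeds. We call the maps
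\[(y,\eta)\mapsto(y+f(\eta),\eta)\quad\text{and}\quad(y,\eta)\mapsto(y,\eta+f(y)),\quad\text{with $f$ smooth},\]
horizontal and vertical \emph{shears}. Our first observation is that a finite composition $\Phi$ of shears can have such invariant rectangles exactly.

Our second observation is that any finite composition of shears is, on a given compact set, the return map of a Riemannian geodesic flow. The direction and the angular momentum of a line in the Euclidean plane are conjugate variables. A translation invariant soft mirror gives an arbitrary shear that preserves the first, and a rotation invariant lens gives an arbitrary shear that preserves the second. We join mirrors and lenses into a device and attach its two ends to a long strip of the round sphere. The strip does not change the return map, but it makes the tori occupy nearly all of the phase space. The result is an annulus, which fits into any surface.

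Finally, the Bohr--Sommerfeld rule gives almost as many quasimodes as there are eigenfunctions. We vary an optical path length in the device to separate their quasi-eigenvalues. Weyl's law then forces most eigenfunctions to be close to a combination of one quasimode and its complex conjugate.

\subsection{Manifolds with maximal \texorpdfstring{$L^p$}{Lp} norm growth}
For a single sequence of eigenfunctions, maximal $L^\infty$ norm growth requires a point at which the looping directions have positive measure \cite{SZ1}, and even the recurrent ones \cite{STZ}. Canzani--Galkowski \cite{CG} proved quantitative results for all $p$ above the critical exponent. Our metrics satisfy these necessary conditions at every point of a segment. On a typical torus, the geodesics of the pencil pass through the focal point infinitely often without ever closing up. Below the critical exponent, maximal growth is governed by concentration in tubes around geodesics; see Blair--Sogge \cite{BS} and Blair \cite{Bl}. As far as we know, the earlier examples with a positive density of maximal eigenfunctions \cite{Ha1,Ha2} all rely on large multiplicities.

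\subsection{Origins of the method}
Designing a lens by Abel inversion is classical; see Luneburg \cite{Lu}. Piecewise linear maps with invariant polygons are also known; see Zolkin--Kharkov--Nagaitsev \cite{ZKN}. The map in Section \ref{sec:map} is a smooth relative of these. Quasimodes on invariant tori, and their comparison with eigenfunctions by counting, go back to Colin de Verdi\`ere \cite{CdV} and Lazutkin \cite{La}. Averaging over a parameter to separate eigenvalues was used, in other settings, by Sarnak \cite{Sa}, Hassell \cite{Has} and Gomes \cite{Go}. The perturbation of closed geodesics in Lemma \ref{lemma:closed} is of the kind used by Klingenberg--Takens \cite{KT}.

\subsection{Notation}
The constants in $\lesssim$, $\gtrsim$ and $O(\cdot)$ may depend on $\ve$ and on the choices made in the construction, but not on the frequency. We write $\|\cdot\|_p$ for the norm of $L^p(\M)$. Geodesics have unit speed. A function is \emph{flat} at a point if all its derivatives, including the one of order zero, vanish there.

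\subsection{Organization of the paper}
Section \ref{sec:pre} contains the facts that we need about Clairaut metrics, Lagrangian quasimodes and null sets. We construct the return map in Section \ref{sec:map} and the metric in Section \ref{sec:metric}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

\subsection{Clairaut metrics}
A Clairaut metric has the form $dz^2+r(z)^2d\phi^2$, where $\phi$ ranges over $\R$. Along a geodesic, the Clairaut constant $P=r^2\dot\phi$ is conserved, and $\dot z^2=1-P^2/r^2$. Hence,
\begin{equation}\label{eq:escape}
\text{no geodesic stays forever in a region where $z$, $\phi$ and $r$ are bounded.}
\end{equation}
Indeed, either $|\dot\phi|$ is bounded below, or $|\dot z|=1$.

Where $r'>0$, we write the metric as $\mu(r)^2dr^2+r^2d\phi^2$. Let $\mu$ be smooth and positive on $[r_0,r_1]\subset(0,\infty)$, and let $J\subset(r_0,r_1)$ be a compact interval. A geodesic that moves inward from $r=r_1$ with $P\in J$ turns at $r=P$ and comes back to $r=r_1$. Denote by $\Theta(P)$ the change in $\phi$, and by $T(P)$ the time taken.

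\begin{lemma}\label{lemma:Abel}
\begin{enumerate}[\rm(i)]
\item Let $\chi\in C^\infty(J)$. For every large constant $B$, one can change $\mu$ away from $r_1$, keeping it smooth and positive, so that $\Theta$ becomes $\Theta+\chi+B$ on $J$.
\item There is a smooth $\nu$, vanishing near $r_1$, such that replacing $\mu$ by $\mu+\tau\nu$ for small $\tau$ preserves $\Theta$ and adds $\tau$ to $T$ on $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set
\[\mathcal A\mu(P)=2\int_P^{r_1}\sqrt{1-P^2/r^2}\,\mu(r)\,dr.\]
Then $\Theta=-(\mathcal A\mu)'$ and $T=\mathcal A\mu+P\Theta$. In the variables $r^2$ and $P^2$, the operator $\mathcal A$ is a fractional integral of order $\frac32$, applied to a constant multiple of $\mu/r^2$. Its inverse is a fractional integral of order $\frac12$ followed by two derivatives. So if $F$ is smooth and vanishes for $P\ge b$, where $b<r_1$, then $F=\mathcal A\nu$ for a smooth $\nu$ that vanishes for $r\ge b$. Taking $F=1$ on $J$ proves (ii).

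For (i), fix $\max J<b_1<b_2<r_1$. Choose a smooth $\nu_1$, vanishing for $r\ge b_1$, with $-(\mathcal A\nu_1)'=\chi$ on $J$. Let $m\in C_c^\infty(b_1,b_2)$ be non-negative with integral one, and set
\[\nu_0(r)=\frac1\pi\int_r^\infty\frac{b\,m(b)}{\sqrt{b^2-r^2}}\,db.\]
Then $\nu_0$ is smooth and non-negative. It is positive for $r\le b_1$ and vanishes for $r\ge b_2$. The identity
\[\int_P^b\frac{dr}{r\sqrt{r^2-P^2}\sqrt{b^2-r^2}}=\frac{\pi}{2Pb}\]
gives $-(\mathcal A\nu_0)'=1$ on $J$. For large $B$, the function $\mu+\nu_1+B\nu_0$ is positive and has the required property.
\end{proof}

\subsection{Lagrangian quasimodes}
Let $\Lambda\subset S^*\M$ be an embedded torus, invariant under the geodesic flow. It is then Lagrangian in $T^*\M$. Suppose that it has angle coordinates in which the generator $X$ of the flow is constant, and give it the corresponding Haar probability measure. The Bohr--Sommerfeld condition on $\lambda>0$ is
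\begin{equation}\label{eq:BS}
\lambda\oint_\gamma\xi\,dx\in2\pi\Big(\Z+\frac{\operatorname{ind}\gamma}{4}\Big)\quad\text{for all }\gamma\in H_1(\Lambda,\Z),
\end{equation}
where $\operatorname{ind}$ is the Maslov index. We use the following standard properties of Maslov's canonical operator; see Maslov--Fedoriuk \cite{MF} and Duistermaat \cite{D}.

\begin{thm}\label{thm:WKB}
There is a differential operator $\mathcal D$ on $\Lambda$, and for each large $\lambda$ satisfying \eqref{eq:BS} a linear map $I_\lambda:C^\infty(\Lambda)\to C^\infty(\M)$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The function $I_\lambda a$ is microlocalized on $\Lambda$ and supported in a prescribed neighborhood of its projection, and $\|I_\lambda a\|_2=\|a\|_{L^2(\Lambda)}+O(\lambda^{-1})$.
\item $(\Delta-\lambda^2)I_\lambda a=I_\lambda(-2i\lambda Xa+\mathcal Da)+O_{L^2}(\lambda^{-1})$.
\item Let a non-degenerate phase $\varphi(x,\eta)$, with $\eta\in\R$, parametrize a small piece of $\Lambda$. Microlocally there,
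\[I_\lambda1(x)=\lambda^{\frac12}\int e^{i\lambda\varphi(x,\eta)}\big(a_0(x,\eta)+O(\lambda^{-1})\big)\,d\eta,\]
where $a_0$ is a constant of modulus one times a smooth positive function.
\end{enumerate}
The errors in {\rm(i)} and {\rm(ii)} are bounded in terms of $\|a\|_{C^k}$, linearly and for a fixed $k$. For a compact smooth family of metrics and tori, the bounds are uniform, and $\mathcal D$ can be chosen to depend smoothly on the parameters.
\end{thm}

\subsection{Null sets}
\begin{lemma}\label{lemma:null}
Let $F(z,s)$ be a smooth vector-valued function on an open subset of $\R^2\times\R^d$ which is not flat at any point. Then $\{z:F(z,s)=0\}$ is a null set for almost every $s$.
\end{lemma}
\begin{proof}
At each zero of $F$, some derivative of a component of $F$ vanishes and has non-zero gradient. So the zero set lies in countably many hypersurfaces, and we apply Fubini's theorem.
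\end{proof}

\section{A return map with invariant rectangles}\label{sec:map}
Let $\mathcal R=\{(y,\eta):|y|<\frac\pi2,\ |\eta|<1\}$. Introduce coordinates $(q_1,q_2)$ by
\[y=\frac{\sqrt\pi}{2}(q_1-q_2)\quad\text{and}\quad\eta=\frac{1}{\sqrt\pi}(q_1+q_2).\]
Then $dy\wedge d\eta=dq_1\wedge dq_2$, and $\mathcal R=\{|q_1|+|q_2|<\sqrt\pi\}$.

\subsection{The map}
Let $t>0$ be small. Denote by $\mathcal W$ the set of smooth functions $W:\R\to\R$ such that $W(x)=|x|$ for $|x|\ge\frac t4$ and $\sup|W'|<\frac54$. Given $W_1,W_2\in\mathcal W$, set
\[f_i(x)=W_i\big(x+\tfrac t2\big)-W_i\big(x-\tfrac t2\big)\quad\text{and}\quad w(x)=\tfrac12\Big(W_2\big(x+\tfrac t2\big)+W_2\big(x-\tfrac t2\big)\Big).\]
Then $|f_i|\le\frac{5t}4$. For $|x|\ge\frac{3t}4$, we have $f_i(x)=t\sgn x$ and $w(x)=|x|$. Moreover, $W_1(x)$ and $w(x)$ differ from $|x|$ by at most $t$. Define
\[S_1(q)=\big(q_1+\tfrac12f_2(q_2),\,q_2\big),\quad S_2(q)=\big(q_1,\,q_2-f_1(q_1)\big),\quad\Phi=S_1S_2S_1,\]
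and
\[H(q)=W_1(q_1)+w(q_2).\]
Every element of $\mathrm{SL}_2(\R)$ is a product of linear shears. Hence, $\Phi$ is also a finite composition of shears in the coordinates $(y,\eta)$. Denote by $\phi^s$ the flow of the vector field $Y=(\partial_{q_2}H,-\partial_{q_1}H)$, and put $E_0=20t$.

\begin{lemma}\label{lemma:map}
We have $\Phi=\phi^t$ on $\{H\ge E_0-t\}$. For $E\ge E_0-t$, the set $\{H=E\}$ is a smooth closed curve. It encloses the area $2E^2+c_0$, where $c_0$ is independent of $E$ and $|c_0|\le4t^2$. It contains the vertical segment
\begin{equation}\label{eq:segment}
\Big\{(y,\eta):y=\frac{\sqrt\pi}{2}E,\ |\eta|\le t\Big\}.
\end{equation}
\end{lemma}
\begin{proof}
On $\{H\ge19t\}$, we have $\max(|q_1|,|q_2|)\ge8t$. Suppose first that $|q_2|\ge8t$, and let $e=\sgn q_2$. Both applications of $S_1$ add $\frac{et}2$ to $q_1$. So
\[\Phi(q)=\Big(q_1+et,\ q_2-e\big(W_1(q_1+et)-W_1(q_1)\big)\Big).\]
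This is $\phi^t(q)$, because $\dot q_1=e$ and $\dot q_2=-W_1'(q_1)$ along the trajectory. Suppose next that $|q_1|\ge8t$, and let $e=\sgn q_1$. Then $S_2$ subtracts $et$ from $q_2$. From the definitions,
\[\tfrac12\big(f_2(q_2)+f_2(q_2-et)\big)=e\big(w(q_2)-w(q_2-et)\big).\]
This is the change in $q_1$ under the flow $\dot q_1=w'(q_2)$, $\dot q_2=-e$. So again $\Phi(q)=\phi^t(q)$.

The set $\{H=E\}$ agrees with $\{|q_1|+|q_2|=E\}$ except at the four corners. There it is one of the graphs $|q_2|=E-W_1(q_1)$ with $|q_1|\le\frac t4$, or $|q_1|=E-w(q_2)$ with $|q_2|\le\frac{3t}4$. These change the enclosed area by an amount that does not depend on $E$ and is at most $4t^2$. The segment \eqref{eq:segment} lies on the side $q_1-q_2=E$.
\end{proof}

\subsection{Periodic points}
The map $\Phi$ need not be integrable near the origin, so the next lemma requires an argument.

\begin{lemma}\label{lemma:periodic}
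There are $W_1,W_2\in\mathcal W$ for which the periodic points of $\Phi$ form a null set in $\R^2$.
\end{lemma}
\begin{proof}
We work with $\widetilde\Phi=S_2S_1^2$, which is conjugate to $\Phi$ by $S_1$. Let $\widetilde\Phi^n(z)=z$. We claim that $\widetilde\Phi^n-\mathrm{id}$ is not flat at $z$ when it is regarded as a function of the point and of finitely many parameters in $(W_1,W_2)$.

The derivative $D\widetilde\Phi^n(z)$ is an alternating product of upper and lower factors
\[\begin{pmatrix}1&f_2'(x)\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\-f_1'(x)&1\end{pmatrix},\]
where $x$ runs through the successive values of $q_2$ and $q_1$ on the orbit. Call a factor \emph{active} if $|x|<\frac{3t}4$. The inactive factors are the identity. For the active ones,
\[f_i'(x)=\begin{cases}
1+W_i'(x+\frac t2), & \text{if }-\frac{3t}4<x<-\frac t4,\\
2, & \text{if }|x|\le\frac t4,\\
1-W_i'(x-\frac t2), & \text{if }\frac t4<x<\frac{3t}4.
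\end{cases}\]
During a run of steps with no active upper factor, $|q_2|\ge\frac{3t}4$. Since $|f_1|<\frac{3t}2$, the sign of $q_2$ does not change, and $q_1$ moves in one direction by steps of length $t$. The same holds with the roles exchanged. In particular, a periodic orbit has active factors of both types.

Delete the inactive factors and, reading the product cyclically, merge adjacent factors of the same type. By the previous paragraph, at most two factors are merged at a time. If there are two, their arguments have the form $x$ and $x+t$, and $f_i'(x)+f_i'(x+t)=2$. Hence, $D\widetilde\Phi^n(z)$ is conjugate to an alternating product of upper and lower unipotent matrices. Up to sign, each off-diagonal entry is $2$ or $1\pm W_i'(x)$, with $x$ in a finite subset of $(-\frac t4,\frac t4)$.

Perturb $W_1$ and $W_2$ so that their values on this finite set stay fixed and their derivatives vary freely. The orbit does not change, and $D\widetilde\Phi^n(z)$ is a polynomial in these derivatives. Evaluate this polynomial where they all equal $3$. Every off-diagonal entry then has modulus at least $2$. Such an alternating product is not the identity, by the usual ping-pong argument. Indeed, if $|v_1|>|v_2|$ and $|b|\ge2$, then $|v_2+bv_1|>|v_1|$, so each factor increases the maximum norm of a suitable vector. Therefore, $D\widetilde\Phi^n(z)-\mathrm I$ is a non-zero polynomial, which proves the claim.

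Let $Z_n$ be the set of fixed points of $\widetilde\Phi^n$ in the closed disc of radius $n$. It is compact, and its measure is upper semicontinuous in $(W_1,W_2)$. By compactness, we can combine finitely many of the families above into one family for which $\widetilde\Phi^n-\mathrm{id}$ is nowhere flat near $Z_n$. Lemma \ref{lemma:null} then shows that $|Z_n|=0$ for a dense set of $(W_1,W_2)$. So the conditions $|Z_n|<\frac1k$ are open and dense. The space $\mathcal W\times\mathcal W$ is open in an affine Fr\'echet space, and Baire's theorem gives a pair for which every $Z_n$ is null. Each periodic point lies in some $Z_n$.
\end{proof}

\subsection{Choice of parameters}
Let $\delta>0$ be small, depending on $\ve$. Set $E_1=\sqrt\pi-2\delta$ and
\[\beta=\min\Big\{\cos y\sqrt{1-\eta^2}:|q_1|+|q_2|\le\sqrt\pi-\delta\Big\}>0.\]
Choose a closed rectangle $Q\subset\mathcal R$ that contains
\begin{equation}\label{eq:disc}
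\Big\{(y,\eta)\in\mathcal R:\cos y\sqrt{1-\eta^2}\ge\beta\Big\}.
\end{equation}
Since $\Phi$ moves points by $O(t)$, we can fix $t<\frac{\delta}{20}$ so that $\Phi(Q)\subset\mathcal R$ for all $W_1,W_2\in\mathcal W$. Then fix $W_1$ and $W_2$ as in Lemma \ref{lemma:periodic}. The disc $\{H\le E_1+t\}$ is invariant under $\Phi$, and it is contained in the set \eqref{eq:disc}.

\section{Construction of the metric}\label{sec:metric}

\subsection{Mirrors and lenses}
We describe an oriented line in $\R^2$ by its direction $(\cos\theta,\sin\theta)$ and its angular momentum $\ell=x_1\sin\theta-x_2\cos\theta$. A rotation about the origin adds a constant to $\theta$, and a translation is a vertical shear of $(\theta,\ell)$. Fix $0<\theta_0<\frac1{100}$ and $r_*<1$ such that
\begin{equation}\label{eq:rstar}
|\eta|<r_*\cos\theta_0\quad\text{on }Q\cup\Phi(Q).
\end{equation}
Call a compact set of lines \emph{narrow} if $|\theta|\le\theta_0$ on it.

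\begin{defn}[Passages]
Let $\mathcal L$ and $\Psi(\mathcal L)$ be narrow. A \emph{passage} that realizes $\Psi$ on $\mathcal L$ is a Riemannian surface homeomorphic to a closed square. Two opposite sides are its entrance and its exit. They have collars that are identified isometrically with a right collar of a segment of $\{x_1=X_-\}$ and a left collar of a segment of $\{x_1=X_+\}$, respectively. We require two properties.
\begin{enumerate}[(P1)]
\item Each line $l\in\mathcal L$ crosses the entrance, continues as a geodesic through the interior, and crosses the exit as the line $\Psi(l)$. The union of these geodesic segments is called the \emph{beam}.
\item A geodesic confined to the beam cannot stay in the passage forever, and it cannot enter and leave through the same side.
\end{enumerate}
\end{defn}

\begin{lemma}[Mirrors]\label{lemma:mirror}
Let $\mathcal L$ be narrow, and let $X_\pm\in\R$ be arbitrary. Every vertical shear $\Psi$ is realized on $\mathcal L$ by a passage whose entrance and exit coordinates induce opposite orientations. The metric belongs to a smooth family, indexed by small $\tau$, that preserves $\Psi$ and adds $\tau$ to all the transit times.
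\end{lemma}
\begin{proof}
Take a Clairaut metric with $r=1$ for $z\ge0$, with $r'>0$ for $z<0$, and with $\inf r<\frac12$. Map the plane isometrically to the $(\phi,z)$-plane by a rotation through $-\frac\pi4$ and a translation, so that the entrance lies at a large height $d$ above $\{z=0\}$. For the exit, use the same rotation followed by the reflection $z\mapsto-z$, and again place it at height $d$.

A line of angle $\theta$ has Clairaut constant $P=\cos(\frac\pi4-\theta)$, which is a coordinate for $|\theta|\le\theta_0$. It comes back to $\{z>0\}$ as its mirror image, translated along $\{z=0\}$ by an amount that depends only on $P$. So the transit map is a vertical shear. Adding $\chi(P)$ to this translation changes $\ell$ by $\pm\chi(P)\sin(\frac\pi4-\theta)$, and this sine does not vanish. By Lemma \ref{lemma:Abel}(i), we can therefore obtain $\Psi$, after moving the exit along $\{z=0\}$ by a large constant $B$.

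In $\{z\ge0\}$, the beam consists of an incoming and an outgoing tube, which are disjoint for large $B$. Let the passage be the union of two flat quadrilaterals around these tubes and a rectangle in $\{z\le0\}$ that contains the rest of the beam.

If $d$ is large compared with the widths of the beam at the entrance and at the exit, then any segment that runs the length of a tube makes an angle less than $\frac\pi8$ with its axis. So a geodesic confined to the beam has $P>0$ if it crosses either side forward, and $P<0$ if it crosses either side backward. Together with \eqref{eq:escape}, this gives (P2). The last assertion is Lemma \ref{lemma:Abel}(ii).
\end{proof}

\begin{lemma}[Lenses]\label{lemma:lens}
Let $\Psi(\theta,\ell)=(\theta+\chi(\ell),\ell)$. Suppose that $\mathcal L$ and $\Psi(\mathcal L)$ are narrow, and that $|\ell-R|\le\frac R{100}$ on $\mathcal L$ for some $R>0$. Then $\Psi$ is realized on $\mathcal L$ by a passage with $X_\pm=\pm4R$.
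\end{lemma}
\begin{proof}
The universal cover of the punctured plane has the Clairaut metric $dr^2+r^2d\phi^2$, and the Clairaut constant is $\ell$. By Lemma \ref{lemma:Abel}(i), we can change the metric in $\{r<2R\}$ so that each outgoing line is rotated by $\chi(\ell)+B$, with $B$ large. Place the entrance on $\{x_1=-4R\}$, and the exit on the rotation of $\{x_1=4R\}$ by $B$. Then the transit map is $\Psi$. As before, the passage consists of two disjoint flat pieces and a coordinate rectangle in $\{r\le2R\}$.

In their own coordinates, both flat tubes lie in $\{|x_2+R|\le\frac R{10}\}$. A segment in a tube that joins $\{|x_1|=4R\}$ to $\{r=2R\}$ has slope at most $\frac1{10}$. So it has $\ell>0$ when traversed forward, and $\ell<0$ when traversed backward. With \eqref{eq:escape}, this gives (P2).
\end{proof}

A general horizontal shear is obtained from a lens by conjugating with the vertical shear $\ell\mapsto\ell+R$, for large $R$. Passages are glued exit to entrance along a segment that contains the cross-section of the beam. Since $X_\pm$ are arbitrary for mirrors, we can always match the positions by inserting mirrors that realize the identity. Thus:
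\begin{equation}\label{eq:chain}
\begin{gathered}
\text{a composition of shears, all of whose partial products map $\mathcal L$ to narrow sets,}\\
\text{is realized on $\mathcal L$ by a chain of passages from $\{x_1=0\}$ to $\{x_1=0\}$.}
\end{gathered}
\end{equation}

\subsection{The strip and the horns}
For $N\in\N$, consider the round strip
\[\Big\{(s,y):0\le s\le2\pi N,\ |y|\le y_*\Big\}\quad\text{with the metric }\cos^2y\,ds^2+dy^2.\]
Its area is less than $4\pi N$. We describe a geodesic that crosses a meridian $\{s=\text{const}\}$ with $\dot s>0$ by $(y,\eta)\in\mathcal R$, where $\eta=\dot y$. It is part of a great circle, on which
\begin{equation}\label{eq:latitude}
\text{the minimum of the cosine of the latitude is }\cos y\sqrt{1-\eta^2}.
\end{equation}
Choose $y_*<\frac\pi2$ so that the geodesics from $Q\cup\Phi(Q)$ stay in $\{|y|<y_*\}$. Each of them crosses the strip in time $2\pi N$ and arrives with the same $(y,\eta)$.

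We now convert this wide family of geodesics into a narrow set of lines. In Fermi coordinates $(z,y)$ about a meridian, the round metric is $dz^2+\cos^2z\,dy^2$. Fix $r_2>1$ with $\arcsin\frac1{r_2}<\frac{\theta_0}2$. For small $\kappa>0$, put $z_1=1+\frac{r_2}\kappa$. The \emph{horn} has the Clairaut metric $dz^2+r(z)^2dy^2$ for $0\le z<z_1$, where
\[r(z)=\cos z\ \text{ near }0,\qquad r>r_*\ \text{ on }[0,1],\qquad r(z)=\kappa(z_1-z)\ \text{ for }z\ge1.\]
The map $x=-(z_1-z)(\cos\kappa y,\sin\kappa y)$ identifies $\{z\ge1,\ |\kappa y|<\frac\pi2\}$ with a flat half disc in $\{x_1<0\}$. We place the flat end of the horn on $\{x_1=0\}$.

The geodesic that starts from $z=0$ with data $(y,\eta)$, where $|\eta|<r_*$, has Clairaut constant $\eta$. It reaches $z=1$ at the position $y+h_0(\eta)$, where $h_0$ is odd. For $\eta$ as in \eqref{eq:rstar}, $h_0(\eta)$ is bounded independently of $\kappa$. The geodesic continues as the line
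\[\theta=\kappa\big(y+h_0(\eta)\big)-\arcsin\frac{\eta}{r_2},\qquad\ell=\frac\eta\kappa.\]
So the transit map of the horn is $D_\kappa S$, where
\[D_\kappa(y,\eta)=\Big(\kappa y,\frac\eta\kappa\Big)\quad\text{and}\quad S(y,\eta)=\Big(y+h_0(\eta)-\frac1\kappa\arcsin\frac\eta{r_2},\ \eta\Big).\]
A second copy, reflected by $x\mapsto-x$ and traversed in the opposite direction, has the transit map $SD_\kappa^{-1}$. For small $\kappa$, the sets $D_\kappa S(Q)$ and $D_\kappa S^{-1}\Phi(Q)$ are narrow. We retain a square-shaped part of each horn that contains the corresponding beam.

By \eqref{eq:escape}, no geodesic confined to the beam stays in a horn forever. Suppose that such a geodesic enters through the flat end. Since it crosses $\{x_1=0\}$ inside the beam, \eqref{eq:rstar} gives
\[|\ell|\le|x_2|<\frac{r_*}{\kappa}.\]
So its Clairaut constant has modulus less than $r_*$, and it does not turn back in $\{z\le1\}$. Hence,
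\begin{equation}\label{eq:horn}
\text{a geodesic confined to the beam that enters through the flat end reaches $z=0$.}
\end{equation}

\subsection{Closing the ring}
Denote by $\Sigma$ the meridian $\{s=2\pi N\}$. We regard $Q$ as a set of unit covectors over $\Sigma$ that point in the direction of increasing $s$.

\begin{prop}\label{prop:metric}
There is a constant $V$ such that for every $N\in\N$, there is a smooth family of metrics $g_\tau$ on $\M$, $0\le\tau\le\tau_0$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The surface $(\M,g_\tau)$ contains the round strip, it is round near $\Sigma$, and its area is at most $4\pi N+V$.
\item The geodesic from $z\in Q$ first returns to $\Sigma$ at $\Phi(z)$, after the time $\mathcal T(z)+\tau$. Here, $\mathcal T\ge2\pi N$ is independent of $\tau$.
\item Let $\Omega_\tau\subset\M$ be the union of the geodesics that start from $\{H\le E_1+t\}$. The closed geodesics contained in $\Omega_\tau$ form a null set in $S^*\M$.
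\end{enumerate}
\end{prop}
\begin{proof}
Fix a factorization of $\Phi$ into shears, and set
\[\Psi=D_\kappa S^{-1}\Phi S^{-1}D_\kappa^{-1}.\]
Conjugation by $D_\kappa$ takes shears to shears, so $\Psi$ is a composition of shears. The images of $D_\kappa S(Q)$ under the partial products are the set $D_\kappa S^{-1}\Phi(Q)$ and the images under $D_\kappa$ of finitely many compact sets that do not depend on $\kappa$. They are all narrow if $\kappa$ is small. By \eqref{eq:chain}, $\Psi$ is realized on $D_\kappa S(Q)$ by a chain of passages.

Attach the first horn to the strip along $\Sigma$, then this chain, then the second horn, and finally glue to the strip along $\{s=0\}$. The metric is smooth, since it is round or flat on both sides of each seam. The return map on $Q$ is
\[SD_\kappa^{-1}\Psi D_\kappa S=\Phi.\]
The ring is an annulus or a M\"obius band. After inserting one more mirror that realizes the identity, if necessary, it is an annulus. Let $\tau$ be the parameter of Lemma \ref{lemma:mirror} in one of the mirrors.

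Embed a smoothly bounded compact annulus that contains the beams in a disc in $\M$, and extend the metrics smoothly to $\M$. Multiplying by a function that equals one near the annulus and is small outside a thin collar, we arrange that the complement has area at most one. We choose the annulus to contain the strip, using a slightly wider strip in the gluing. The horns and the passages do not depend on $N$. This proves (i) and (ii).

For (iii), let $\gamma$ be a complete geodesic in $\Omega_\tau$. In each horn and passage, it is confined to the beam. By (P2) and \eqref{eq:horn}, it enters the strip. The coordinate $s$ is monotone on $\gamma$ there, so $\gamma$ crosses the whole strip. Reversing it if necessary, we may assume that $\dot s>0$. By \eqref{eq:latitude} and the choice of $\beta$, we have $\cos y\ge\beta$ on the part of $\Omega_\tau$ in the strip. Using \eqref{eq:latitude} again, $\gamma$ crosses $\Sigma$ in the set \eqref{eq:disc}, and hence in $Q$. By (ii), it comes back to the strip in the same direction, and the argument repeats. So if $\gamma$ is closed, it passes through a periodic point of $\Phi$. Now (iii) follows from Lemma \ref{lemma:periodic}.
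\end{proof}

\subsection{The remaining closed geodesics}
\begin{lemma}\label{lemma:closed}
Fix $\tau$. There are arbitrarily small $\rho\in C^\infty(\M)$, vanishing on $\Omega_\tau$, such that the closed geodesics of $e^{2\rho}g_\tau$ have measure zero.
\end{lemma}
\begin{proof}
The compact set $\Omega_\tau$ is the closure of its interior. So every such $\rho$ is flat on it, and the geodesics contained in $\Omega_\tau$ do not depend on $\rho$. They are covered by Proposition \ref{prop:metric}(iii).

Identify the cosphere bundles of the conformal metrics by radial projection. Let $Z_k(\rho)$ be the compact set of initial data of the geodesics that have a period in $[\frac1k,k]$ and reach a point at $g_\tau$-distance at least $\frac1k$ from $\Omega_\tau$. Its measure is upper semicontinuous in $\rho$.

Consider one such geodesic, with one such period. Choose a short arc of it outside $\Omega_\tau$ that contains no crossing point, with Fermi coordinates $(s,y)$. Add to $\rho$ a multiple of $\chi(s)y^2$, cut off near the arc, where $\chi\ge0$ is a non-zero bump function. The curve remains a geodesic, and the curvature along it changes by a non-zero multiple of $\chi$. The first variation of the linearized Poincar\'e map is represented by a non-zero multiple of the quadratic form $\int\chi J^2\,ds$ on normal Jacobi fields $J$. This form is positive definite. Hence, the Poincar\'e map minus the identity is not flat as a function of the point and the parameter.

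As in Lemma \ref{lemma:periodic}, compactness and Lemma \ref{lemma:null} show that $Z_k(\rho)$ is null for a dense set of $\rho$. Baire's theorem, in the Fr\'echet space of smooth functions vanishing on $\Omega_\tau$, finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The tori and their actions}
For $E_0\le E\le E_1$, let $\Lambda_{E,\tau}\subset S^*\M$ be the flow-out of the curve $\{H=E\}\subset Q$. By Lemma \ref{lemma:map} and Proposition \ref{prop:metric}, it is an embedded invariant torus. Its projection lies in the interior of $\Omega_\tau$. The function $H$ extends to a smooth first integral near these tori. So the Liouville--Arnold theorem gives angle coordinates that depend smoothly on $(E,\tau)$.

We use the following basis of cycles. The first is the curve $\{H=E\}$, oriented by $\phi^s$. The second follows the geodesic from $z$ to $\Phi(z)=\phi^t(z)$ and returns to $z$ along $\phi^s$. The canonical one-form restricts to $\alpha=\eta\,dy$ on the section. So the two actions are
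\[A_1=2E^2+c_0\quad\text{and}\quad A_2=\mathcal T(z)+\tau-\int_0^t\alpha(Y)(\phi^sz)\,ds.\]
The geodesic flow preserves the contact form, so $\Phi^*\alpha-\alpha=d\mathcal T$. On the other hand, Cartan's formula gives
\[(\phi^t)^*\alpha-\alpha=d\Big(\int_0^t\alpha(Y)\circ\phi^s\,ds-tH\Big).\]
Therefore, for a constant $T_0$,
\begin{equation}\label{eq:actions}
A_1=2E^2+c_0\quad\text{and}\quad A_2=T_0+\tau-tE.
\end{equation}
The integral in the definition of $A_2$ is $O(t)$, with an absolute constant. So $A_2\ge2\pi N-1$ if $\delta$ is small. The frequency vector $\omega$ of the flow annihilates $\partial_E(A_1,A_2)$. Hence,
\begin{equation}\label{eq:freq}
\omega=\omega_2\Big(\frac t{4E},1\Big)\quad\text{with }\omega_2\gtrsim1.
\end{equation}

The Maslov indices do not depend on $(E,\tau)$. Thus, \eqref{eq:BS} says that $\lambda(A_1,A_2)\in\Gamma$, where $\Gamma$ is a fixed translate of $2\pi\Z^2$. Call $m\in\Gamma$ \emph{admissible} for $\tau$ if
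\[m=\lambda_m\big(A_1(E_m),A_2(E_m,\tau)\big)\quad\text{with }\lambda_m>0\text{ and }E_0\le E_m\le E_1.\]
Since $A_1/A_2$ is increasing in $E$, the numbers $\lambda_m$ and $E_m$ are unique. The Jacobian of $(\lambda,E)\mapsto\lambda(A_1,A_2)$ has modulus $\lambda(4EA_2+tA_1)$. Counting lattice points in a sector, we obtain
\begin{equation}\label{eq:count}
\#\{m\text{ admissible}:\lambda_m\le L\}\ge\frac{(2\pi N-1)(E_1^2-E_0^2)}{4\pi^2}L^2-O(L).
\end{equation}

\subsection{Quasimodes}
Let $\widetilde c(E,\tau)$ be the mean of $\mathcal D1$ on $\Lambda_{E,\tau}$, with $\mathcal D$ as in Theorem \ref{thm:WKB}. It is a smooth function. For admissible $m$, set
\[\mu_m=\lambda_m^2+\operatorname{Re}\widetilde c(E_m,\tau)\quad\text{and}\quad\mathcal I_m=\Big[\mu_m-\lambda_m^{-\frac18},\ \mu_m+\lambda_m^{-\frac18}\Big].\]
Let $K$ be the power of two with $K\le\lambda_m<2K$. Call $m$ \emph{non-resonant} if
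\[\dist\Big(\frac{kt}{4E_m},\Z\Big)\ge K^{-\frac14}\quad\text{for all integers }1\le k\le K^{\frac18}.\]
The excluded values of $E$ form $O(K^{1/4})$ intervals of total length $O(K^{-1/8})$. So the number of resonant points in this dyadic range is $O(K^{2-1/8}+K^{5/4})=o(K^2)$.

\begin{lemma}\label{lemma:quasi}
Let $m$ be admissible and non-resonant, and let $\lambda=\lambda_m$ be large. There is $v_m\in C^\infty(\M)$, supported in $\Omega_\tau$, such that
\[\|v_m-I_\lambda1\|_2\lesssim\lambda^{-\frac34}\quad\text{and}\quad\|(\Delta-\mu_m)v_m\|_2\lesssim\lambda^{-\frac34}.\]
\end{lemma}
\begin{proof}
Expand $\mathcal D1-\widetilde c$ in a Fourier series on the torus. Let $b$ be the part with frequencies $(k_1,k_2)$ such that $|k_1|\le K^{1/8}$. The rest is $O(\lambda^{-\infty})$ in every $C^k$ norm. By \eqref{eq:freq} and the non-resonance condition, we can solve $2iXa=b$ with $\|a\|_{C^k}\lesssim_k\lambda^{1/4}$. Put $v_m=I_\lambda(1+\lambda^{-1}a)$. By Theorem \ref{thm:WKB},
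\[(\Delta-\lambda^2-\widetilde c)v_m=I_\lambda(-2iXa+\mathcal D1-\widetilde c)+O_{L^2}(\lambda^{-\frac34})=O_{L^2}(\lambda^{-\frac34}).\]
Since $\Delta$ is self-adjoint, replacing $\widetilde c$ by its real part does not increase the norm of the left-hand side.
\end{proof}

\subsection{Separation of the quasi-eigenvalues}
Call an admissible $m$ \emph{isolated} if $\mathcal I_m$ is disjoint from $\mathcal I_{m'}$ for every other admissible $m'$.

\begin{lemma}\label{lemma:isolated}
For almost every $\tau\in[0,\tau_0]$, the number of admissible $m$ with $\lambda_m\le L$ that are not isolated is $o(L^2)$.
\end{lemma}
\begin{proof}
Differentiate $m=\lambda_m(A_1,A_2)$ in $\tau$, with $m$ fixed. By \eqref{eq:actions},
\[\partial_\tau\lambda_m=-\frac{\lambda_m}{\ol T(E_m,\tau)}\quad\text{and}\quad\partial_\tau E_m=\frac{A_1}{4E_m\ol T(E_m,\tau)},\quad\text{where }\ol T=A_2+\frac{tA_1}{4E}.\]
In particular, $\lambda_m$ and $E_m$ are monotone in $\tau$. Since $|c_0|\le4t^2$ and $E\ge20t$,
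\begin{equation}\label{eq:twist}
\partial_E\ol T=-\frac t2-\frac{tc_0}{4E^2}\le-\frac t4.
\end{equation}

Let $K$ be a large power of two, and let $m\ne m'$. The values of $\tau$ for which both points are admissible and $K\le\lambda_m<2K$ form an interval. On it, set $F(\tau)=\mu_m-\mu_{m'}$. Wherever $|F|\le1$, we have $\lambda_m^2-\lambda_{m'}^2=O(1)$, and therefore
\[|E_m-E_{m'}|\gtrsim\frac{|m-m'|}K.\]
At such points,
\[F'=-2\lambda_m^2\Big(\frac1{\ol T(E_m,\tau)}-\frac1{\ol T(E_{m'},\tau)}\Big)+O(1).\]
By \eqref{eq:twist}, $|F'|\gtrsim K|m-m'|$, and the sign of $F'$ is determined by the sign of $E_m-E_{m'}$. The latter depends only on the slopes of $m$ and $m'$, and not on $\tau$. Hence,
\[\Big|\Big\{\tau:|F(\tau)|\le3K^{-\frac18}\Big\}\Big|\lesssim\frac{K^{-\frac18}}{K|m-m'|}.\]

Let $B_K(\tau)$ be the number of non-isolated $m$ with $K\le\lambda_m<2K$. Only pairs with $|m|,|m'|\lesssim K$ contribute, and $\sum_{m'}|m-m'|^{-1}\lesssim K$ for each $m$. Thus,
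\[\int_0^{\tau_0}B_K(\tau)\,d\tau\lesssim K^{2-\frac18}.\]
It follows that $\sum_KK^{-2}B_K(\tau)<\infty$ for almost every $\tau$, which proves the lemma.
\end{proof}

\subsection{From quasimodes to eigenfunctions}
Choose $\delta$ so small, and then $N$ so large, that
\begin{equation}\label{eq:choice}
\frac{(2\pi N-1)(E_1^2-E_0^2)}{2\pi^2}>\Big(1-\frac\ve3\Big)\frac{4\pi N+V+1}{4\pi}.
\end{equation}
This is possible because $E_1^2-E_0^2\to\pi$ as $\delta\to0$, and $V$ does not depend on $N$. Fix $\tau$ as in Lemma \ref{lemma:isolated}. Then fix $\rho$ as in Lemma \ref{lemma:closed}, so small that
\[g=e^{2\rho}g_\tau\]
has area at most $4\pi N+V+1$. This metric satisfies Theorem \ref{thm:main}(i). Since $g=g_\tau$ on $\Omega_\tau$, Lemma \ref{lemma:quasi} holds for $g$.

Call $m$ \emph{good} if it is admissible, non-resonant and isolated, and $\lambda_m$ is large. Let $G(L)$ be the number of good $m$ with $\mathcal I_m\subset[0,L^2]$. Let $\mathcal N(L)$ be the number of eigenvalues of $\Delta$ in $[0,L^2]$, counted with multiplicity. Weyl's law gives $\mathcal N(L)\sim\frac{\Area(\M)}{4\pi}L^2$. By \eqref{eq:count}, \eqref{eq:choice}, Lemma \ref{lemma:isolated} and the bound on the resonant points,
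\begin{equation}\label{eq:most}
2G(L)\ge\Big(1-\frac\ve3\Big)\mathcal N(L)\quad\text{for all large }L.
\end{equation}

Let $m$ be good, and write $\lambda=\lambda_m$. The torus $\Lambda_{E_m,\tau}$ is disjoint from its image under $\xi\mapsto-\xi$, since the two cross $\Sigma$ in opposite directions. So $v_m$ and $\ol{v_m}$ are asymptotically orthonormal. By Lemma \ref{lemma:quasi} and the spectral theorem, each of them lies within
\[O\big(\lambda^{\frac18}\lambda^{-\frac34}\big)=O\big(\lambda^{-\frac58}\big)\]
of the spectral subspace of $\mathcal I_m$. Hence, $\mathcal I_m$ contains at least two eigenvalues. These intervals are disjoint, so at most $\mathcal N(L)-2G(L)$ of those in $[0,L^2]$ contain more than two.

Let $\mathcal J$ be the set of $j$ such that $\lambda_j^2$ lies in an interval $\mathcal I_m$, with $m$ good, that contains exactly two eigenvalues. By \eqref{eq:most},
\[\#\{j\in\mathcal J:\lambda_j\le L\}\ge2\big(3G(L)-\mathcal N(L)\big)\ge(1-\ve)\mathcal N(L)\]
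for large $L$. In view of Weyl's law, $\mathcal J$ has lower density at least $1-\ve$. For $j\in\mathcal J$, the projections of $v_m$ and $\ol{v_m}$ span the spectral subspace of $\mathcal I_m$. Therefore, whatever the orthonormal basis is,
\begin{equation}\label{eq:close}
u_j=a_jI_\lambda1+b_j\ol{I_\lambda1}+O_{L^2}\big(\lambda^{-\frac58}\big),\quad\text{where }|a_j|^2+|b_j|^2=1+o(1).
\end{equation}

\subsection{\texorpdfstring{$L^p$}{Lp} estimate of \texorpdfstring{$u_j$}{uj}}
Let $j\in\mathcal J$ be large. Replacing $u_j$ by its conjugate if necessary, we may assume that $|a_j|\ge\frac12$ in \eqref{eq:close}. Use Fermi coordinates $x=(z,y)$ about $\Sigma$, and set
\[y_0=\frac{\sqrt\pi}2E_m\quad\text{and}\quad x_0=(0,y_0).\]
By \eqref{eq:segment}, the torus contains the covectors $(\sqrt{1-\eta^2},\eta)$ at $x_0$ for all $|\eta|\le t$. Near the covector $(1,0)$ at $x_0$, it is the flow-out of this pencil. So it is parametrized there by the phase
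\[\varphi(x,\eta)=\eta(y-y_0)+\int_0^z\sqrt{1-\frac{\eta^2}{\cos^2z'}}\,dz'.\]
The important point is that $\varphi(x_0,\eta)=0$ for all $\eta$.

Let $\chi$ be a cutoff that equals one near $x_0$. Let $\psi\ge0$ be a smooth cutoff that equals one near $\xi=(1,0)$. Choose their supports small, uniformly in $E_m$, and define
\[\mathcal Bf=\frac1{(2\pi)^2}\int e^{ix_0\cdot\xi}\,\psi\Big(\frac\xi\lambda\Big)\widehat{\chi f}(\xi)\,d\xi.\]
This is the integral of $\chi f$ against a Schwartz bump of height $\lambda^2$ and width $\lambda^{-1}$. By H\"older's inequality,
\begin{equation}\label{eq:test}
|\mathcal Bf|\lesssim\lambda^{\frac2p}\|f\|_p\quad\text{uniformly for }2\le p\le\infty.
\end{equation}
By Theorem \ref{thm:WKB}(iii) and stationary phase,
\[\mathcal B(I_\lambda1)=\lambda^{\frac12}\int\psi\big(\sqrt{1-\eta^2},\eta\big)\,a_0(x_0,\eta)\,d\eta+O\big(\lambda^{-\frac12}\big).\]
The integrand has constant argument, so $|\mathcal B(I_\lambda1)|\gtrsim\lambda^{1/2}$. The reversed torus does not meet the support of the cutoffs, so $\mathcal B(\ol{I_\lambda1})=O(\lambda^{-\infty})$. By \eqref{eq:test} with $p=2$, the error in \eqref{eq:close} contributes $O(\lambda^{3/8})$. Hence,
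\[|\mathcal Bu_j|\gtrsim\lambda^{\frac12}.\]
Since $\lambda_j\sim\lambda$, another application of \eqref{eq:test} gives
\[\|u_j\|_p\gtrsim\lambda_j^{\frac12-\frac2p}\quad\text{for all }6\le p\le\infty,\]
with a constant independent of $j$, $p$ and the basis. After discarding finitely many elements of $\mathcal J$, this finishes the proof of Theorem \ref{thm:main}.

\begin{rmk}
Theorem \ref{thm:SZ} applies to the metric just constructed. So every eigenbasis has a single subsequence of lower density at least $1-\ve$ that saturates \eqref{eq:Sogge} for every $p\ge6$ and for no $p<6$. These eigenfunctions behave like zonal harmonics at their focal points, but the focal points move along a segment of $\Sigma$ as $E_m$ varies. This is how they avoid the obstruction from the local Weyl law mentioned in the introduction.
\end{rmk}

\end{document}
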